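\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\F}{\mathbf F}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\FSym}{\operatorname{FSym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\underline{#1 step}:}

\title{Embedding a-T-menable groups into finitely presented simple a-T-menable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a finitely generated group with the Haagerup property and solvable word problem, we construct a finitely presented simple group which contains it and still has the Haagerup property.
\end{abstract}

\section{Introduction}

A countable group has the {\it Haagerup property}, or is {\it a-T-menable}, if it carries a proper conditionally negative definite function \cite{CCJJV}. Amenable groups and free groups are examples, and every a-T-menable group satisfies the Baum--Connes conjecture with coefficients \cite{HK}.

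Cornulier, Stalder and Valette \cite{CSV1,CSV2} showed that lamplighter groups over a-T-menable groups are a-T-menable. From a half-space $U$ in the base group they form half-spaces $E(U,\mu)$, consisting of the states where the lamplighter stands in $U$ and the lamps outside $U$ are in a prescribed position $\mu$. We apply this idea to an embedding problem.

Finitely generated subgroups of finitely presented simple groups have solvable word problem, and Boone and Higman \cite{BH} conjectured the converse. After partial results such as \cite{BBMZ,BLW}, the conjecture was settled in a recent preprint \cite{OAI1}, and the simple group can even be taken of type $F_\infty$ \cite{OAI2}. To our knowledge, none of these constructions is known to preserve the Haagerup property. The finitely presented simple a-T-menable groups we know of come from particular families: Thompson's groups and their relatives \cite{Far,Hug}, lattices in products of trees \cite{BM}, and the amenable example of \cite{OAI3}. We show that the Boone--Higman conjecture holds inside the class of a-T-menable groups.

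\begin{Thm}\label{main}
A finitely generated a-T-menable group embeds into a finitely presented simple a-T-menable group if and only if its word problem is solvable.
\end{Thm}

What we carry through the construction is the Haagerup property of a lamplighter group. For a group $Q$ acting on a set $X$, put $L(Q)=(\Z/2\Z)^{(X)}\rtimes Q$. Call a group $Q$ of permutations of an infinite set $X$ {\it admissible} if it is finitely generated and transitive, has finitely generated point stabilizers and finitely many orbits on $X\times X$, and $L(Q)$ is a-T-menable. Theorem \ref{main} follows from the next two results.

\begin{Thm}\label{perm}
Every finitely generated a-T-menable group $G$ embeds into the derived subgroup of an admissible group $Q$. If $G$ has solvable word problem, $Q$ can be chosen finitely presented.
\end{Thm}

\begin{Thm}\label{simple}
If $Q$ is admissible, then $[Q,Q]$ embeds into a finitely generated simple a-T-menable group, which can be chosen finitely presented if $Q$ is.
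\end{Thm}

Passing through permutation groups with these finiteness properties is an idea of Belk and Zaremsky \cite{BZ,Zar}. In place of their twisted Brin--Thompson groups we use near-automorphisms of a tree of infinite valence. These are inspired by Le Boudec's groups \cite{LeB}, quasi-automorphism groups \cite{NSG} and shift-similar groups \cite{MZ}, and we study them with a Stein--Farley complex \cite{Ste,Far}. The proof of Theorem \ref{perm} borrows from Higman's rope trick \cite{Hig}, the Neumann--Neumann embedding \cite{NN}, and Kharlampovich's use of counter machines (see \cite{KMS}). We do not use \cite{OAI1,OAI2,OAI3}.

Sections \ref{sperm} and \ref{ssimple} contain the proofs of Theorems \ref{perm} and \ref{simple}. Some consequences are drawn in Section \ref{scons}.

\section{Proof of Theorem \ref{perm}}\label{sperm}

We begin with notation and four lemmas. The Haagerup property passes to subgroups, finite direct products, free products, directed unions and extensions with amenable quotient \cite[Chapter 6]{CCJJV}; we use this freely. ``Almost all'' means all but finitely many, and $0\in\N$. We write $\FSym$ for the finitary symmetric group, $A=\Alt(5)$ and $[g,h]=ghg^{-1}h^{-1}$. In a wreath product with lamp group $Q$, the copies of $q$ and $Q$ at the position $z$ are $q^{(z)}$ and $Q^{(z)}$. If $Q\le\Sym(X)$, then $Q^Z\rtimes\Sym(Z)$ acts faithfully on $X\times Z$, and we call $X\times\{z\}$ the {\it block} $z$.

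For $k\le3$ let $D_k=A*\langle b\rangle*\Z^k$, where $b$ has infinite order and the elements of $\Z^k$ are written $t^x$. Put
$$r_x=\{[a,t^xbt^{-x}]:a\in A\},\qquad C_k=D_k/\langle\!\langle r_x:x\in\N^k\rangle\!\rangle .$$
Then $C_k$ is the semidirect product by $\Z^k$ of a graph product of copies of $A$ and $\Z$, over a graph with decidable adjacency. Hence $C_3$ is a-T-menable \cite{AD}, has solvable word problem \cite{Gre}, and contains each $C_k$. It also contains $\langle b\rangle*\Z^3$, and therefore $\F*\Z^3$ for every finitely generated free group $\F$.

A {\it family of rank $k$} in a group is the image of $\bigcup_{x\in\N^k}r_x$ under a homomorphism from $D_k$. A {\it commutator presentation} expresses a group as the quotient of a finitely presented group by finitely many families. Its {\it weight} is the sum of their ranks, so weight $0$ gives a finite presentation.

\begin{Lem}\label{perfect}
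Let $\alpha,\beta:D_k\to\Gamma$ be homomorphisms with commuting images. If $d\mapsto\alpha(d)\beta(d)$ kills $r_x$, then so do $\alpha$ and $\beta$.
\end{Lem}

\noindent{\it Proof:} The set $\alpha(r_x)$ lies in $\beta(D_k)$, so it is central in $\alpha(D_k)$. Thus $a\mapsto\alpha([a,t^xbt^{-x}])$ is a homomorphism from $A$ to an abelian group, and is trivial.\hfill$\square$

\medskip
Let $\Omega=\{*_1,\dots,*_5\}$. For $z\notin\Omega$ put $\sigma_z=(z\;*_1)$ and $A_z=\Alt(\{z,*_2,\dots,*_5\})$.

\begin{Lem}\label{cox}
For any group $Q$ and set $Z$, the group $Q\wr\FSym(\Omega\sqcup Z)$ is the amalgam of the groups $Q\wr\Sym(\Omega\cup\{z\})$, $z\in Z$, over $Q\wr\Sym(\Omega)$, modulo the relations $[A_z,\sigma_{z'}]=1$ for $z\ne z'$.
\end{Lem}

\noindent{\it Proof:} Suppose that the relations of $\Sym(\Omega\cup F)$ hold for some finite $F\subset Z$, and let $z'\notin F$. The involution $\sigma_{z'}$ commutes with $\Sym(\{*_2,\dots,*_5\})$ and with $A_z$ for $z\in F$, and these groups generate the stabilizer of $*_1$. Its product with $(*_1\,*_2)$ has order dividing $3$. These are the remaining Coxeter relations of $\Sym(\Omega\cup F\cup\{z'\})$, so by induction the relations of $\FSym(\Omega\sqcup Z)$ hold. Next, $Q^{(*_2)}$ commutes with $\Sym(\Omega\setminus\{*_2\})$ and all $\sigma_z$, which generate the stabilizer of $*_2$. Its conjugates therefore give one copy of $Q$ for each position, and these commute by $2$-transitivity.\hfill$\square$

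\begin{Lem}\label{blocks}
Let $Q$ be admissible and $Q^{(Z)}\le Q'\le Q^Z\rtimes\Sym(Z)$. Then $Q'$ is admissible provided that:

{\rm(i)} its image in $\Sym(Z)$ is amenable and $2$-transitive;

{\rm(ii)} $Q'$ and the pointwise stabilizer of a block are finitely generated;

{\rm(iii)} $Q'\cap Q^Z=Q^{(Z)}K$, for a subgroup $K$ whose projection $K_F$ to $Q^{Z\setminus F}$ is a-T-menable for arbitrarily large finite sets $F\subset Z$.
\end{Lem}

\noindent{\it Proof:} Pairs of points in distinct blocks form one orbit, and pairs in a common block form finitely many. A point stabilizer is the product of a point stabilizer of $Q$ and the pointwise stabilizer of a block. Finally $L(Q')$ has an amenable quotient with kernel $L(Q)^{(Z)}K$, the directed union of the groups $L(Q)^F\times K_F$.\hfill$\square$

\medskip
Let $Y$ be a disjoint union of three copies of $\N$, and let $H$ be Houghton's group of permutations of $Y$ which are eventually translations on each ray. It is amenable and finitely presented \cite{Br87}, contains $\FSym(Y)$, and is isomorphic to the pointwise stabilizer of any finite set. By \cite{Cor}, $Q\wr_YH$ is finitely presented whenever $Q$ is. Identify the union of the first two rays with $\Z$, the first ray being $\N$, and let $\tau\in H$ be the shift $n\mapsto n+1$. The pointwise stabilizer $H^-$ of the first ray is finitely generated and transitive on the rest of $Y$, and $H=\langle\tau,H^-\rangle$.

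Given a homomorphism $\pi:D\to Q$ and an automorphism $\phi$ of $D$, let $\mathcal R(\pi,\phi)$ be the quotient of $(Q\wr_YH)*D$ by the relations
\begin{equation}\label{ray}
[D,H^-]=[D,Q^{(-1)}]=1,\qquad d=\pi(d)^{(0)}\,\tau\phi(d)\tau^{-1}\quad(d\in D).
\end{equation}

\begin{Lem}\label{raylem}
We have $\mathcal R(\pi,\phi)=Q^{(Y)}DH$, and this group is finitely presented if $Q$ and $D$ are. It maps to $Q^Y\rtimes H$ by the identity on $Q\wr_YH$ and by sending $d$ to the function equal to $\pi\phi^n(d)$ at $n\in\N$ and to $1$ elsewhere.
\end{Lem}

\noindent{\it Proof:} The first relations imply that $Q^{(0)}$ commutes with $\tau D\tau^{-1}$. So the last one need only be imposed on generators, which gives finite presentability. They also imply that $D$ centralizes $Q^{(y)}$ for $y\notin\N$. Iterating the last relation shows that $d$ acts on $Q^{(n)}$ as conjugation by $\pi\phi^n(d)^{(n)}$. Hence $Q^{(Y)}D$ is a subgroup, and by (\ref{ray}) it is normalized by $H^-$ and $\tau$. The stated functions satisfy (\ref{ray}).\hfill$\square$

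\medskip
Replacing $G$ by $G\times C_3$, we assume that $G$ contains $C_3$. The construction has four steps, of which the first two suffice for the first assertion of Theorem \ref{perm}.

Say that a group is {\it enumerated} if it is the quotient of a finitely presented group by relations
\begin{equation}\label{enum}
[w,P_i]=1\qquad(1\le i\le m,\ w\in R_i),
\end{equation}
where each $P_i$ is a homomorphic image of $A$ and each $R_i$ is a recursively enumerable set of words.

\step{1st} $G$ embeds into $[G_1,G_1]$ for a finitely generated a-T-menable group $G_1$. If $G$ has solvable word problem, then $G_1$ is enumerated and has solvable word problem.

Write $\mathcal R(G)$ for $\mathcal R(\mathrm{id}_G,\mathrm{id}_G)$, and $\tilde g$ for the elements of the copy $D$ of $G$. By Lemma \ref{raylem}, $\mathcal R(G)$ embeds into $G^Y\rtimes H$, and the kernel of its map to $H$ is a directed union of finite powers of $G$. So it is a-T-menable, and has solvable word problem if $G$ has. Translation length along the first ray retracts it onto $\langle\tau\rangle$.

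Let $J=\{v\in\Z^5:\sum v_i=0\}\rtimes A$. This group is generated by finitely many conjugates of $A$. Identify $\tau$ with a non-zero vector of $J$, and put $\bar G=\mathcal R(G)*_{\langle\tau\rangle}J$. This group retracts onto the amenable group $J$. The kernel acts on the Bass--Serre tree with trivial edge stabilizers, so it is a free product of a free group and subgroups of $\mathcal R(G)$. Hence $\bar G$ is a-T-menable. If $G$ has solvable word problem then so has $\bar G$, since membership in $\langle\tau\rangle$ is decidable in both factors.

Write $G=\F/N$ with $\F$ free of finite rank, and set
$$G_1=\bigl(\mathcal R(\F)*_{\langle\tau\rangle}J\bigr)\big/\langle\!\langle[\tilde N,J]\rangle\!\rangle .$$
This group is enumerated if $N$ is recursively enumerable. Since $f^{(0)}=[\tilde f,\tau]$ by (\ref{ray}), the subgroup $N^{(0)}$ dies in $G_1$. The subgroup $\tilde N$ is centralized by $J$, $H^-$ and $\F^{(-1)}$, which together with $\tilde\F$ generate $G_1$. So $\tilde N$ is normal, and $G_1/\tilde N=\bar G$. Killing $\F\wr_YH$ and $J$ gives a retraction $G_1\to\F$, injective on $\tilde N$. Therefore $G_1$ embeds into $\bar G\times\F$. The image of $\F^{(0)}$ in $G_1$ is a copy of $G$ consisting of commutators.

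\step{2nd} The group $Q_0=\FSym(X_0)\rtimes G_1$, acting on $X_0=G_1\sqcup\Omega$, is admissible. If $G$ has solvable word problem, $Q_0$ is enumerated.

Here $G_1$ acts on itself by left translation and fixes $\Omega$. As $G_1$ is infinite, the action of $Q_0$ is faithful. It is $2$-transitive, and both $Q_0$ and the stabilizer of $*_5$ are generated by $G_1$ and a finite symmetric group. By Lemma \ref{cox}, $Q_0$ is the quotient of $G_1*\Sym(\Omega\cup\{1\})$ by the relations $[G_1,\Sym(\Omega)]=1$ and
$$[A_1,g\sigma_1g^{-1}]=1\qquad(g\in G_1\setminus\{1\}).$$
These have the form (\ref{enum}) when the word problem is solvable.

It remains to treat $L(Q_0)=W\rtimes G_1$, where $W=(\Z/2\Z)\wr\FSym(X_0)$. We use the half-spaces of \cite{CSV1}, in the measured form of \cite{CSV2}. By \cite[Section 2]{CSV2} there is a left-invariant Borel measure $\nu$ on $2^{G_1}$ such that $d(g,h)=\nu\{U:g\in U,\ h\notin U\}$ is finite and proper. For $w\in W$, let $\supp(w)$ be the finite set of points of $G_1$ which $w$ moves or lights. For $U\subset G_1$ let $W_U=\{w:\supp(w)\subset U\}$, and for each coset $\mu\in W/W_U$ set
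$$E(U,\mu)=\{wg:\ g\in U,\ w\in\mu\}.$$
We have $wE(U,\mu)=E(U,w\mu)$ and $gE(U,\mu)=E(gU,g\mu g^{-1})$. So the conditionally negative definite kernel
$$\Psi(\gamma,\gamma')=\int\sum_\mu\bigl|1_{E(U,\mu)}(\gamma)-1_{E(U,\mu)}(\gamma')\bigr|\,d\nu(U)$$
is left-invariant. For the pair $(1,wg)$ the integrand is at most $2$, and it vanishes unless $U$ cuts the finite set $\{1,g\}\cup\supp(w)$. Thus $\Psi$ is finite. The integrand is at least $1$ if $U$ contains $1$ and misses some $h\in\{g\}\cup\supp(w)$, so $\Psi(1,wg)\ge d(1,h)$ for every such $h$. Since $W_U$ is finite for finite $U$, the kernel $\Psi$ is proper.

\step{3rd} If $Q_0$ is enumerated, it embeds into an admissible group $Q_1$ with a commutator presentation.

Let $Q_0$ be the quotient of the finitely presented group $\tilde Q_0$ by (\ref{enum}), and let $S$ be a finite symmetric generating set of $\tilde Q_0$. Two-counter machines simulate Turing machines \cite[Chapter 14]{Min}. So there is a deterministic two-counter machine which starts in a state $q_0$ with empty counters, never halts, prints an element of $S\cup\{1\}$ at each step, and has states $q_1,\dots,q_m$ with the following property. At the moments when it is in state $q_i$, the product of the letters printed so far runs exactly over the elements represented by $R_i$. (It enumerates the $R_i$, and for $w\in R_i$ it prints $w$, passes through $q_i$, then prints $w^{-1}$.)

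A configuration is a pair $(q,x)$, where $q$ is a state and $x\in\N^3$ records the time and the two counters. Call {\it box} a product of three subsets of $\Z$, each a point or a half-line. A transition $(q,I,v,s',q')$ sends $(q,x)$ to $(q',x+v)$ for $x$ in a box $I\subset\N^3$, and prints $s'$; the first coordinate of $v$ is $1$.

Define functions $f_q$ and $f_{q,s}$ from $\Z^3$ to $\tilde Q_0$, for $s\in S\cup\{1\}$. If the machine visits $(q,x)$, then $f_{q,s}(x)=s$ and $f_q(x)$ is the product printed so far. Otherwise both values are $1$. For $x\ne0$ we have
\begin{equation}\label{rule}
f_{q',s}(x)=\prod f_{q,s}(x-v),\qquad f_{q'}(x)=\prod f_q(x-v)f_{q,s'}(x-v).
\end{equation}
The products are over the transitions $(q,I,v,s',q')$ with $x-v\in I$, and at most one of these contributes a non-trivial factor. We can partition $\Z^3\setminus\{0\}$ into finitely many boxes, on each of which the index sets of the products are constant.

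Let $B$ be the free product of $\Z^3=\{t^x\}$ and a free group with one generator $\hat f$ for each of these functions $f$. Since $Q_0$ contains $C_3$, there is an embedding $\iota:B\to Q_0$. Let $Z=\Z^3\sqcup\{n':n\in\Z\}$. Let $B\times\langle\theta\rangle$, with $\theta$ of infinite order, act on $X_0\times(\Omega\sqcup Z)$ as follows.
\begin{itemize}
\item On the blocks $x\in\Z^3$: $t^v$ translates the blocks, $\hat f$ acts in the block $x$ as $f(x)$, and $\theta$ acts trivially.
\item On the blocks $n'$: $g\in B$ acts in each block as $\iota(g)$, and $\theta$ sends the block $n'$ to the block $(n+1)'$.
\item On the blocks in $\Omega$ the action is trivial.
\end{itemize}
Because of the blocks $n'$, no non-trivial element acts trivially on almost all blocks. We therefore obtain a permutation group
$$Q_1=\bigl(Q_0\wr\FSym(\Omega\sqcup Z)\bigr)\rtimes(B\times\langle\theta\rangle).$$
It is admissible by Lemma \ref{blocks}, with $K$ the free group $\ker(B\to\Z^3)$. For (ii), note that $Q_1$ and the pointwise stabilizer of the block $*_5$ are each generated by $B$, $\theta$ and a wreath product of $Q_0$ with a finite symmetric group.

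We now present $Q_1$. Amalgamate $W_0=\tilde Q_0\wr\Sym(\Omega\cup\{0\})$ and $W_{0'}=\tilde Q_0\wr\Sym(\Omega\cup\{0'\})$ over $W_*=\tilde Q_0\wr\Sym(\Omega)$, and take the free product with $B\times\langle\theta\rangle$. Impose
$$[B,W_*]=[\theta,W_*]=[\theta,W_0]=1.$$
Put $W_x=t^xW_0t^{-x}$ and $W_{n'}=\theta^nW_{0'}\theta^{-n}$. This gives a meaning to $\sigma_z$, $A_z$ and $w^{(z)}$ for all $z\in Z$. Say that $g$ {\it has value} $w\in\tilde Q_0$ at $z$ if $(w^{(z)})^{-1}g$ centralizes $W_z$. Then $g$ normalizes $W_z$. Values respect products and inverses, and if $g$ has value $w$ at $x$, then $t^vgt^{-v}$ has value $w$ at $x+v$.

Impose further that each $\hat f$ has value $f(0)$ at $0$, and that each generator $g$ of $B$ has as value at $0'$ a chosen lift of $\iota(g)$. So far the group is finitely presented. Let $\Gamma$ be its quotient by the following relations.
\begin{itemize}
\item[(a)] $[A_z,\sigma_{z'}]=1$ for distinct $z,z'\in Z$.
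\item[(b)] $[A_x,\rho]=1$ for $x$ in a box of our partition. Here $\rho$ is obtained from one of the equations (\ref{rule}) on that box by replacing each $f(x-v)$ by $t^v\hat ft^{-v}$, and multiplying the inverse of the left side by the right side.
\item[(c)] $[P_i^{(x)},\hat f_{q_i}]=1$ for $1\le i\le m$ and $x\in\N^3$.
\end{itemize}
All these relations hold in $Q_1$. If $A'$ is an image of $A$, then the relations $[t^xA't^{-x},g]=1$ for $x$ in a box are conjugate to a family of rank at most $3$. The same is true of the relations $[A',t^xgt^{-x}]=1$, and with $\theta$ in place of $t$. Thus (b) and (c) amount to finitely many families. So does (a), after conjugating one of $z,z'$ to $0$ or $0'$; in the mixed case we use that $\theta$ centralizes each $W_x$.

\medskip
{\bf Claim:} The natural surjection $\Gamma\to Q_1$ is injective.

\medskip
{\bf Proof of the claim:} By (a) and Lemma \ref{cox}, the subgroup $\Lambda$ generated by the $W_z$ is a quotient of $\tilde Q_0\wr\FSym(\Omega\sqcup Z)$. Since $W_x$ is generated by $W_*$ and $A_x$, relation (b) says that $\rho$ has value $1$ at $x$. It follows that $\hat f$ has value $f(x)$ at every $x\in\Z^3$. Indeed, this was imposed at $0$. At the other points with non-positive time coordinate the products in (\ref{rule}) are empty. The remaining points follow by induction on time.

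Now (c) gives the relations (\ref{enum}) in one lamp or another, hence in all of them. So $\Lambda$ is a quotient of $Q_0\wr\FSym(\Omega\sqcup Z)$, and it injects into $Q_1$. The generators of $B$ have values at every $n'$, since they commute with $\theta$. Thus each generator of $B\times\langle\theta\rangle$ permutes the groups $W_z$, and $\Gamma=\Lambda\cdot(B\times\langle\theta\rangle)$. The claim follows from the decomposition of $Q_1$ as a semidirect product.

\step{4th} Let $Q$ be an admissible group containing $C_3$, with a commutator presentation of positive weight. Then $Q$ embeds into an admissible group with a commutator presentation of smaller weight.

Let $\tilde Q$ be the finitely presented group of the presentation, and let $\pi:D_k\to\tilde Q$ define one of the families, with $k\ge1$. We first arrange that $\pi$ induces an {\it injection} $C_k\to Q$. After adding finitely many relations of $Q$ to $\tilde Q$, we may lift an embedding $C_k\to Q$ to a homomorphism $\pi':D_k\to\tilde Q$. In $\tilde Q\wr(\Z/2\Z)$, impose the family given by $(\pi,\pi')$, and impose the other families in the first coordinate. By Lemma \ref{perfect} this presents $Q\wr(\Z/2\Z)$, with unchanged weight. That group is admissible by Lemma \ref{blocks}, and we replace $Q$ by it.

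Let $e$ be the last basis vector of $\Z^k$. Let $\phi$ be the automorphism of $D_k$ which fixes $A$ and $\Z^k$ and sends $b$ to $t^ebt^{-e}$, so that $\phi(r_x)=r_{x+e}$. The group $\mathcal R(\pi,\phi)$, formed with $\tilde Q$, is finitely presented. Let $Q'$ be its image in $Q^Y\rtimes H$. Let $\Gamma$ be its quotient by the other families, placed in $\tilde Q^{(0)}$, and by the family of rank $k-1$ given by the inclusion $D_{k-1}\to D_k$. This presentation has smaller weight, and $\Gamma$ maps onto $Q'$.

Suppose that $r_x\subset D_k$ dies in $\Gamma$. By (\ref{ray}) and Lemma \ref{perfect}, so do $\pi(r_x)^{(0)}$ and $r_{x+e}$. By induction, $r_x$ and $\pi(r_x)^{(0)}$ die for all $x\in\N^k$. Hence the image $\Lambda$ of $\tilde Q^{(Y)}$ in $\Gamma$ is isomorphic to $Q^{(Y)}$, and $D_k\to\Gamma$ factors through $C_k$.

Let $\lambda dh\in\Lambda D_kH=\Gamma$ map to $1$ in $Q'$. Then $h=1$, and $\pi\phi^n(d)=1$ in $Q$ for large $n$. By injectivity, $\phi^n(d)$ is trivial in $C_k$, hence in $\Gamma$. Iterating (\ref{ray}) gives $d\in\Lambda\tau^n\phi^n(d)\tau^{-n}=\Lambda$, so $\lambda d=1$. Thus $\Gamma\cong Q'$.

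Finally we apply Lemma \ref{blocks} to $Q'$, with $K$ the image of $D_k$. The pointwise stabilizer of the block $-1$ is generated by $K$, $Q^{(0)}$ and the stabilizer of $-1$ in $H$. The kernel of $D_k\to Q$ is mapped into itself by $\phi$. So if $F\cap\N=\{0,\dots,n-1\}$, then $K_F$ is isomorphic to the image of $\pi\phi^n$ in $Q$, which is a-T-menable. Hence $Q'$ is admissible.

\medskip
Starting from $Q_1$ and repeating the 4th step, we reach weight $0$.\hfill$\square$

\section{Proof of Theorem \ref{simple}}\label{ssimple}

Let $Q\le\Sym(X_Q)$ be admissible. The group $Q'=Q\times H$ acts on $X'=X_Q\times Y$, and is again admissible: $L(Q')$ has the amenable quotient $H$, and the kernel is a directed union of subgroups of finite powers of $L(Q)$. Put
$$X=X'\sqcup(\N\times\{1,2,3\}),\qquad\hat X=X'\sqcup(\Z\times\{1,2,3\}).$$
Let $P=Q'\times\Z^3$ act on $\hat X$, with $\Z^3$ translating the three lines. Then $L(P)=L(Q')\times((\Z/2\Z)\wr\Z)^3$ is a-T-menable. For $p\in P$ the symmetric difference of $pX$ and $X$ is finite. If $p\ne1$, then $p$ moves infinitely many points of $X$.

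Let $T$ be the group of permutations of $X$ which agree almost everywhere with an element of $P$. It contains $Q$ and $\FSym(X)$. For a finite set $F\subset X$, choose a bijection $j_F:X\to X\setminus F$ which agrees almost everywhere with an element of $P$, taking $j_\emptyset=\mathrm{id}$. It is unique up to right multiplication by $T$, and it conjugates $T$ onto the pointwise stabilizer of $F$.

\step{1st} $T$ is finitely generated, and is finitely presented if $Q$ is.

Take $\Omega$ inside the three rays of $X$, and let $H_\Omega\cong H$ be its pointwise stabilizer in the Houghton group of these rays. The group $Q'\times H_\Omega$ acts on $X\setminus\Omega$ with finitely generated stabilizers and finitely many orbits on pairs. By Lemma \ref{cox}, $\FSym(X)\rtimes(Q'\times H_\Omega)$ is obtained from $Q'\times H_\Omega$ by adding finitely many generators and relations. We need one group $\Sym(\Omega\cup\{z\})$ for each orbit, centralized by the stabilizer of $z$. We also need $Q'\times H_\Omega$ to centralize $\Sym(\Omega)$, and one relation $[A_z,\sigma_{z'}]=1$ for each orbit of pairs. This semidirect product maps onto $T$. The kernel is normally generated by the relation identifying one transposition of $H_\Omega$ with the same transposition in $\FSym(X)$.

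\medskip
We now define the main group. Let $X^*$ be the tree of finite words over $X$, with root $\emptyset$ and edges $(u,x)\in X^*\times X$. Let $\mathcal E$ be the monoid of injections $e:X^*\to X^*$ for which there are elements $p(e,u)\in P$, trivial for almost all $u$, such that
$$e(ux)=e(u)\,p(e,u)(x)\qquad\text{for almost all edges }(u,x).$$
The $p(e,u)$ are unique, and $p(e'e,u)=p(e',eu)p(e,u)$. We embed $T$ into $\mathcal E$ by letting it act on the first letter.

A {\it partition} is a finite list $(e_1,\dots,e_n)$ in $\mathcal E$ whose images partition $X^*$. Almost every edge of $X^*$ is then the image of an edge under some $e_i$. This gives the following {\it gluing property}: if $e_1',\dots,e_n'\in\mathcal E$ have disjoint images, the map $g$ defined by $ge_i=e_i'$ belongs to $\mathcal E$. In particular the bijections in $\mathcal E$ form a group $\Sigma$, which acts transitively on partitions with $n$ parts.

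Call an edge $(u,x)$ {\it rigid} for $e$ if $e(uxw)=e(u)\,p(e,u)(x)\,w$ for all $w\in X^*$. Let $\Delta(e)$ consist of $\emptyset$ and the words $ux$ with $(u,x)$ not rigid. This is a {\it subtree}, by which we mean a finite non-empty set closed under prefixes. For $u\notin\Delta(e)$ we have $p(e,u)=1$. So $e$ is determined by $\Delta(e)$, its restriction to $\Delta(e)$, and the $p(e,u)$ for $u\in\Delta(e)$. In particular $\mathcal E$ is countable. For $g\in\Sigma$ we have $g\Delta(g)=\Delta(g^{-1})$, since $g$ maps its rigid edges to rigid edges of $g^{-1}$.

\step{2nd} $\Sigma$ is a-T-menable.

We read an element of $\Sigma$ as a lamplighter state at each vertex of the tree. For $x\in X$, let $g[u,x]\in\mathcal E$ be the map $w\mapsto g(uxw)$. For $x\in\hat X\setminus X$, let $g[u,x]$ be an extra symbol $\bot$, fixed by $\Sigma$. Let $\omega:\mathcal E\cup\{\bot\}\to\Z/2\Z$ be a random function with independent uniform values. Then $\omega^g:e\mapsto\omega(ge)$ has the same law as $\omega$.

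Given $g\in\Sigma$ and $v=gu$, put $p=p(g,u)$ and define $\lambda:\hat X\to\Z/2\Z$ by
$$\lambda(px)=\omega(g[u,x])-\omega(1[v,px]).$$
The two arguments of $\omega$ coincide exactly when $(u,x)$ is a rigid edge or when $x,px\notin X$. So $\lambda$ is finitely supported. The element $\beta_v(g,\omega)=\lambda p$ of $L(P)$ is trivial unless $v\in g\Delta(g)$. Since $g\circ h[u,x]=(gh)[u,x]$, the middle terms cancel in the product below, and we get
$$\beta_{gv}(gh,\omega)=\beta_{gv}(g,\omega)\,\beta_v(h,\omega^g).$$
Let $\psi$ be a proper conditionally negative definite function on $L(P)$, with $\psi\ge1$ off the identity. Set $\Psi(g)=\mathbf E\sum_v\psi(\beta_v(g,\omega))$, which is finite. Then
$$\Psi(g^{-1}h)=\mathbf E\sum_v\psi\bigl(\beta_v(g,\omega)^{-1}\beta_v(h,\omega)\bigr),$$
so $\Psi$ is conditionally negative definite.

Fix $R>0$. Choose finite sets $F\subset\hat X$ and $P_0\subset P$ such that $\psi(\lambda p)\le2R$ implies that $\lambda$ is supported in $F$ and $p\in P_0$. Suppose that $\Psi(g)\le R$. For each $u$, we have $\psi(\beta_{gu}(g,\omega))\le2R$ with probability greater than $1/2$. Hence $p=p(g,u)\in P_0$. If $(u,x)$ is not rigid, then $\lambda(px)\ne0$ with probability $1/2$. The two events meet, so $x\in P_0^{-1}F$; moreover $u$ contributes at least $1/2$ to $\Psi(g)$.

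It follows that $\Delta(g)$ consists of words of length at most $2R$ over the finite set $P_0^{-1}F$. The same holds for $g\Delta(g)=\Delta(g^{-1})$, because $\Psi(g^{-1})=\Psi(g)$. This leaves finitely many possibilities for $g$, so $\Psi$ is proper.

\step{3rd} $\Sigma$ acts on a simply connected cube complex with finitely many orbits of cubes.

For $u\in X^*$ and finite $F\subset X$, define $s_{u,F}\in\mathcal E$ by $\emptyset\mapsto u$ and $xw\mapsto u\,j_F(x)\,w$. For a subtree $\Delta$ and $u\in\Delta$, put $F_u=\{x:ux\in\Delta\}$. The maps $s_{u,F_u}$, $u\in\Delta$, form a partition. To {\it expand} a coset $eT$ along $\Delta$ is to replace it by the cosets $es_{u,F_u}T$. Changing the representative $e$ only translates $\Delta$ by an element of $T$. Expanding the new cosets further amounts to enlarging $\Delta$. Conversely, by the gluing property, any two parts of a partition can be {\it merged} into one.

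The vertices of our complex $\mathcal K$ are the sets $\{e_1T,\dots,e_nT\}$, where $(e_i)$ is a partition and $n\ge3$. We call $n$ the {\it height}. The stabilizer of such a vertex in $\Sigma$ is $T\wr\Sym(n)$. Write $v\le w$ if $w$ is obtained by expanding the cosets of $v$ along subtrees; these subtrees are determined by $v$ and $w$, once representatives are fixed. A {\it cut} of $v$ is one of the maps $e_is_{x,\emptyset}$ with $x\in X$. Performing it means expanding $e_iT$ along $\{\emptyset,x\}$. For each finite set of cuts of $v$, we attach a cube on the vertices obtained by performing its subsets.

Any two vertices have a common upper bound. Indeed, expanding each $e_iT$ along $\Delta(e_i)$ produces only cosets of the form $s_{u,F}T$. Let $\Delta$ be any subtree containing the words $u$ and $ux$, $x\in F$, for all these cosets. Then they expand further to the vertex $\{s_{u,F_u}T:u\in\Delta\}$.

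Two ascending edge paths with the same endpoints add the same words to the subtrees, in two orders compatible with the prefix order. They differ by interchanges of consecutive incomparable words, that is, by squares. Joining all vertices of a loop to a common upper bound now shows that $\mathcal K$ is connected and simply connected.

Consider the descending link of a vertex $\{e_1T,\dots,e_nT\}$. Its vertices are the pairs $(i,c)$ with $c\in e_jT$ for some $j\ne i$. Here $c$ is the cut being undone; call $i$ the parent and $j$ the child. Suppose that $c_1,\dots,c_l$ have distinct children and the same parent $i$. Choose $F=\{x_1,\dots,x_l\}$ and glue a map $e$ by $es_{\emptyset,F}=e_i$ and $es_{x_r,\emptyset}=c_r$. The coset $eT$ does not depend on the choices, since $T$ is transitive on $l$-tuples of distinct points and $j_FTj_F^{-1}$ is the pointwise stabilizer of $F$. So a set of at most $n-3$ pairs spans a simplex, necessarily unique, exactly when the children are distinct and no child is a parent.

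Let $n\ge10$. Then three pairwise adjacent vertices of the link span a triangle. Any four vertices involve at most eight indices, so they have a common neighbour. Thus the link is connected, every loop of length at most $4$ is null-homotopic, and every longer loop can be shortened. So the link is simply connected.

By the Morse lemma \cite[Section 2]{BB}, the subcomplex $\mathcal K_9$ spanned by the vertices of height at most $9$ is connected and simply connected. It has finitely many orbits of cubes, as $T$ contains $\FSym(X)$.

\step{4th} $\Sigma$ has a simple subgroup $M$ containing $[\Sigma,\Sigma]$.

Let $e,e'$ be two parts of a partition with at least three parts. Let $T^e$ be the copy of $T$ acting as $eTe^{-1}$ on the image of $e$ and trivially elsewhere. The {\it swap} $(e\;e')$ exchanges $e(w)$ and $e'(w)$ for all $w$, and fixes the other words. By merging the remaining parts, we see that all the groups $T^e$ are conjugate in $\Sigma$, and so are all swaps. Let $M$ be the normal subgroup generated by the swaps.

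The group $\Sigma$ is transitive on the vertices of $\mathcal K$ of each height, and on the edges between two consecutive heights. So it is generated by the vertex stabilizers along an ascending ray starting at height $3$. Choose a ray whose vertices all contain a common coset $e_0T$. Each of these stabilizers is generated by $T^{e_0}$ and swaps, so $\Sigma=MT^{e_0}$. As $T^{e_0}$ commutes with its conjugate by a swap, $\Sigma/M$ is abelian. Note that every $T^e$ maps onto $\Sigma/M$. The swap $(e\;e')$ commutes with $T^{e''}$ for a third part $e''$, so all swaps are conjugate in $M$.

Let $N$ be a normal subgroup of $M$ containing some $g\ne1$, and pick $u$ with $gu\ne u$. For large enough $F$, the image $U$ of $s_{u,F}$ is disjoint from $gU$. Indeed, it suffices that $F$ contain the non-rigid edges at $u$ and, if one of $u,gu$ is a prefix of the other, the edge at $u$ which leads towards $gu$ or whose image leads towards $u$. Split $s_{u,F}$ into six parts, and let $A\le M$ permute five of them. For $h,h'\in A$ we have $[h,h']=[[h,g],h']\in N$, so $A\le N$. A double transposition of parts is a swap of two merged parts. Hence $N$ contains a swap, and $N=M$.

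\step{5th} $M$ is finitely generated, and is finitely presented if $T$ is.

Consider a cube of $\mathcal K_9$ with bottom vertex $\{e_1T,\dots,e_nT\}$, and let $F_i\subset X$ index its cuts in $e_iT$. Its stabilizer in $\Sigma$ contains with finite index the product of the $n\ge3$ groups $T^e$ with $e=e_is_{\emptyset,F_i}$. Each factor maps onto $\Sigma/M$, so $M$ has the same orbits of cubes as $\Sigma$.

The stabilizer of the cube in $M$ contains with finite index the kernel of the resulting map $T^n\to\Sigma/M$. This kernel is a fibre product of finitely generated groups over a finitely generated abelian group, so it is finitely generated. It projects onto every pair of factors, and a subgroup of a direct product of finitely presented groups with this property is finitely presented \cite[Theorem A]{BHMS}.

Thus $M$ acts on the simply connected complex $\mathcal K_9$ with finitely many orbits of cells and finitely generated stabilizers, which are finitely presented if $T$ is. So $M$ is finitely generated, and in the latter case it is finitely presented by Brown's theorem \cite{Br84}.

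\medskip
Since $[Q,Q]\le[\Sigma,\Sigma]\le M$, and $M$ is a-T-menable by the 2nd step, the proof is complete.\hfill$\square$

\section{Simple groups \`a la Hall and Boone--Higman}\label{scons}

Hall \cite{Hal} showed that every countable group embeds into a finitely generated simple group. The parts of Theorems \ref{perm} and \ref{simple} which do not involve the word problem give an a-T-menable version for finitely generated groups. We can apply it to Osajda's non-exact a-T-menable groups \cite{Osa}, since exactness passes to subgroups.

\begin{Cor}
Every finitely generated a-T-menable group embeds into a finitely generated simple a-T-menable group. In particular, there is a finitely generated simple group which is a-T-menable but not exact.\hfill$\square$
\end{Cor}

Finitely generated linear groups have solvable word problem, and countable subgroups of $\mathrm{GL}_2$ over a field are a-T-menable \cite{GHW}. Theorem \ref{main} and \cite{HK} therefore give:

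\begin{Cor}
Let $G$ be a finitely generated amenable group with solvable word problem, or a finitely generated subgroup of $\mathrm{GL}_2$ over a field. Then $G$ embeds into a finitely presented simple group which is a-T-menable, and so satisfies the Baum--Connes conjecture with coefficients.\hfill$\square$
\end{Cor}

There are finitely presented solvable groups whose word problem is solvable but arbitrarily hard \cite{KMS}. The word problem of a finitely generated subgroup reduces in linear time to that of the ambient group, whence:

\begin{Cor}
For every recursive function $f$, there is a finitely presented simple a-T-menable group whose word problem cannot be solved in time $f$.\hfill$\square$
\end{Cor}

Our proof relies on extensions with amenable quotient, which do not preserve the class $\mathcal{PW}$ of groups acting properly on a discrete space with walls. We do not know whether Theorem \ref{main} holds for that class.

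\begin{thebibliography}{CCJJV}\small

\bibitem[AD]{AD} Y. Antol\'\i n, D. Dreesen. The Haagerup property is stable under graph products. arXiv:1305.6748.

\bibitem[BB]{BB} M. Bestvina, N. Brady. Morse theory and finiteness properties of groups. Invent. Math. 129 (1997).

\bibitem[BBMZ]{BBMZ} J. Belk, C. Bleak, F. Matucci, M. Zaremsky. Hyperbolic groups satisfy the Boone--Higman conjecture. arXiv:2309.06224.

\bibitem[BH]{BH} W. Boone, G. Higman. An algebraic characterization of groups with soluble word problem. J. Austral. Math. Soc. 18 (1974).

\bibitem[BHMS]{BHMS} M. Bridson, J. Howie, C. Miller, H. Short. On the finite presentation of subdirect products and the nature of residually free groups. Amer. J. Math. 135 (2013).

\bibitem[BLW]{BLW} K.-U. Bux, C. Llosa Isenrich, X. Wu. On the Boone--Higman conjecture for groups acting on locally finite trees. arXiv:2408.05673.

\bibitem[BM]{BM} M. Burger, S. Mozes. Lattices in product of trees. Publ. Math. IH\'ES 92 (2000).

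\bibitem[Br84]{Br84} K. Brown. Presentations for groups acting on simply-connected complexes. J. Pure Appl. Algebra 32 (1984).

\bibitem[Br87]{Br87} K. Brown. Finiteness properties of groups. J. Pure Appl. Algebra 44 (1987).

\bibitem[BZ]{BZ} J. Belk, M. Zaremsky. Twisted Brin--Thompson groups. Geom. Topol. 26 (2022).

\bibitem[CCJJV]{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg, A. Valette. {\it Groups with the Haagerup property}. Birkh\"auser, 2001.

\bibitem[Cor]{Cor} Y. de Cornulier. Finitely presented wreath products and double coset decompositions. Geom. Dedicata 122 (2006).

\bibitem[CSV1]{CSV1} Y. de Cornulier, Y. Stalder, A. Valette. Proper actions of lamplighter groups associated with free groups. C. R. Math. Acad. Sci. Paris 346 (2008).

\bibitem[CSV2]{CSV2} Y. Cornulier, Y. Stalder, A. Valette. Proper actions of wreath products and generalizations. Trans. Amer. Math. Soc. 364 (2012).

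\bibitem[Far]{Far} D. Farley. Proper isometric actions of Thompson's groups on Hilbert space. Int. Math. Res. Not. (2003).

\bibitem[GHW]{GHW} E. Guentner, N. Higson, S. Weinberger. The Novikov conjecture for linear groups. Publ. Math. IH\'ES 101 (2005).

\bibitem[Gre]{Gre} E. Green. {\it Graph products of groups}. Thesis, Leeds, 1990.

\bibitem[Hal]{Hal} P. Hall. On the embedding of a group in a join of given groups. J. Austral. Math. Soc. 17 (1974).

\bibitem[Hig]{Hig} G. Higman. Subgroups of finitely presented groups. Proc. Roy. Soc. London Ser. A 262 (1961).

\bibitem[HK]{HK} N. Higson, G. Kasparov. $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space. Invent. Math. 144 (2001).

\bibitem[Hug]{Hug} B. Hughes. Local similarities and the Haagerup property. Groups Geom. Dyn. 3 (2009).

\bibitem[KMS]{KMS} O. Kharlampovich, A. Myasnikov, M. Sapir. Algorithmically complex residually finite groups. Bull. Math. Sci. 7 (2017).

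\bibitem[LeB]{LeB} A. Le Boudec. Groups acting on trees with almost prescribed local action. Comment. Math. Helv. 91 (2016).

\bibitem[Min]{Min} M. Minsky. {\it Computation: finite and infinite machines}. Prentice-Hall, 1967.

\bibitem[MZ]{MZ} B. Mallery, M. Zaremsky. Houghton-like groups from ``shift-similar'' groups. Preprint, 2022.

\bibitem[NN]{NN} B. H. Neumann, H. Neumann. Embedding theorems for groups. J. London Math. Soc. 34 (1959).

\bibitem[NSG]{NSG} B. Nucinkis, S. St.~John-Green. Quasi-automorphisms of the infinite rooted 2-edge-coloured binary tree. Groups Geom. Dyn. 12 (2018).

\bibitem[OAI1]{OAI1} OpenAI. Finite algebraic envelopes and the Boone--Higman conjecture. Preprint, github.com/openai/math, 2026.

\bibitem[OAI2]{OAI2} OpenAI. Simple $F_\infty$ overgroups of groups with decidable word problem. Preprint, github.com/openai/math, 2026.

\bibitem[OAI3]{OAI3} OpenAI. An infinite finitely presented simple amenable group. Preprint, github.com/openai/math, 2026.

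\bibitem[Osa]{Osa} D. Osajda. Small cancellation labellings of some infinite graphs and applications. Acta Math. 225 (2020).

\bibitem[Ste]{Ste} M. Stein. Groups of piecewise linear homeomorphisms. Trans. Amer. Math. Soc. 332 (1992).

\bibitem[Zar]{Zar} M. Zaremsky. Finite presentability of twisted Brin--Thompson groups. Preprint, 2024.

\end{thebibliography}

\end{document}
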